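# Jiang–Su Stability from Actions of Compact Groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose that a compact group acts on a simple, separable, unital $C^*$-algebra $A$. We prove that if the fixed-point algebra is nuclear and absorbs the Jiang–Su algebra, then so does $A$. The group is arbitrary, the fixed-point algebra need not be simple, and no freeness or outerness is required of the action.

&nbsp;

How much of a $C^*$-algebra $A$ is dictated by the fixed-point algebra of a compact group acting on it? For ergodic actions, Høegh-Krohn, Landstad and Størmer [HLS] showed that the spectral subspaces are finite-dimensional and that $A$ is nuclear. This finiteness is what makes $A$ a compact quantum metric space in Rieffel's theorem [Rf]. For general actions, nuclearity and exactness still pass from $A^G$ to $A$ [BO, Theorem 4.5.2].

The structure theory of simple $C^*$-algebras needs more than nuclearity. Its dividing line is $\mathcal Z$-stability, the condition $A\cong A\otimes\mathcal Z$, where $\mathcal Z$ is the Jiang–Su algebra. A simple algebra can fail this condition while carrying a circle action with commutative fixed-point algebra [GK]. For Rokhlin actions, $\mathcal Z$-stability passes down from $A$ to $A^G$ [HW]. The passage upward has been studied mainly for crossed products by discrete groups, which give actions of abelian compact groups when the discrete group is abelian. For these, work of Matui–Sato [MS], Szabó–Wouters [SW] and others led to [O2], which settles all amenable group actions on simple, separable, unital, nuclear, stably finite $\mathcal Z$-stable algebras.

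We obtain the passage upward for every compact group. In short form, the result is:

**Theorem 5.2.** *Let a compact group $G$ act on a simple, separable, unital $C^*$-algebra $A$. If $A^G$ is nuclear and $\mathcal Z$-stable, then $A$ is nuclear and $\mathcal Z$-stable.*

In particular this applies whenever $A^G$ is simple, infinite-dimensional and of finite nuclear dimension. When $G$ is not abelian, its dual acts on $A^G$ by bimodules rather than automorphisms. The commuting families of translated central sequences used in [O2] are then unavailable. We replace them by a martingale, whose variance is controlled by entropy.

Section 1 contains a relative form of the finite multiplicity theorem, and uses it to find invariant elements below arbitrary positive elements. In Section 2 we show that $\mathcal Z$-stability always passes from $A^G$ to $A\rtimes G$, without simplicity or nuclearity. This step uses the character criterion of the recent preprint [O1]. Section 3 deduces that invariant elements are compared in $A$ by invariant traces. Section 4 constructs invariant matrix algebras which are central in $A$, uniformly in these traces. The pieces are assembled in Section 5.

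Two natural questions are not settled here. We do not know whether simplicity of $A$ can be dropped. Nor do we treat fixed-point algebras of finite nuclear dimension which have elementary subquotients, so the ergodic case itself lies outside our theorem.

## 1. Spectral subspaces

Throughout, $A$ is separable and unital, and $\alpha$ is a strongly continuous action of a compact group $G$. Dividing by the kernel, we may take $G$ metrizable. Set $B=A^G$ and $E(a)=\int\alpha_g(a)\,dg$. We write $\precsim$ for Cuntz subequivalence, and $d_\tau(a)=\lim\tau(a^{1/n})$.

For a finite set $S\subseteq\hat G$, let $A_S$ be the corresponding spectral subspace, and let $|S|=\sum_{\pi\in S}(\dim\pi)^2$. The elements of the spaces $A_S$ are called *$G$-finite*. They form a dense $*$-subalgebra. For $z\in A_S$ we have $z=\int k(g)\alpha_g(z)\,dg$, where $k$ is a combination of characters with $\|k\|_2^2=|S|$. The Cauchy–Schwarz inequality, applied to a row of such elements, gives the matrix inequality

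$$[z_i^*z_j]\ \le\ |S|\,[E(z_i^*z_j)]\qquad\text{for } z_1,\dots,z_n\in A_S. \tag{1.1}$$

Let $S^T$ be the set of irreducible constituents of tensor products of at most $T$ members of $S$. Their coefficient functions are polynomials of degree at most $T$ in the $|S|$ coefficient functions of $S$. Hence

$$|S^T|\le (T+1)^{|S|}. \tag{1.2}$$

**1.3 Proposition.** *Suppose that $B$ has an infinite-dimensional irreducible representation. For every full $b\in A_+$ there is a non-zero $e\in B_+$ with $e\precsim b$ in $A$.*

*Proof.* Let $\mathcal H$ carry the representation, and fix a unit vector $\Omega\in\mathcal H$. We regard $B(\mathcal H)$ as a summand of $B^{**}\subseteq A^{**}$. Put $y_\xi=|\xi\rangle\langle\Omega|$ and $p=y_\Omega$. Choose $x_1,\dots,x_L\in A$ with $\sum x_i^*bx_i=1$. Put $\varepsilon=1/(10L^2)$, and choose $S$ and $a_{ij}\in A_S$ with $\|a_{ij}-x_i^*bx_j\|<\varepsilon$.

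Let $X$ be the weak-$*$ closure of $A_S$ in $A^{**}$. By normality, (1.1) persists for $X$ and for $X^*$. As in [HLS], the space $pXp$ is finite-dimensional. Indeed, $E(z^*z')\in\mathbb Cp$ defines an inner product on it. If $z_1,\dots,z_n$ are orthonormal, (1.1) gives $\sum z_iz_i^*\le|S|$. Since $\|z_i\|\ge1$, it also gives $E(z_iz_i^*)\ge p/|S|$. Thus $n\le|S|^2$.

We can therefore choose an infinite orthonormal sequence $(\xi_k)$ such that $y_k=y_{\xi_k}$ satisfies $y_k^*a_{ij}y_l=0$ for $k\ne l$ and all $i,j$. Each step of the choice imposes only finitely many linear conditions. After passing to a subsequence, we also have $\|y_k^*a_{ii}y_k-y_1^*a_{ii}y_1\|<\varepsilon$ for all $i,k$.

By Kadison transitivity, $y_i=b_ip$ with $b_i\in B$. Put $x=\sum_{i\le L}x_ib_i$ and $c=x^*bx$. Then $pcp$ is within $L^2\varepsilon$ of $\sum y_i^*a_{ii}y_i$, which is within $2L\varepsilon$ of $p$. So $pcp\ge p/2$.

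Let $h\in B_+$ have support projection $1-p$. A strictly positive element of the hereditary kernel of the pure state given by $\Omega$ will do. Every state of $A$ vanishing at $h$ is at least $1/2$ at $c$. By compactness of the state space, $c+nh\ge1/4$ for some $n$. Let $e=f(h)$, where $f\ge0$ is continuous, $f(0)=1$, and $f$ vanishes on $[1/(8n),\infty)$. Then $e\neq0$ and $ece\ge e^2/8$. Hence $e\precsim c\precsim b$. ∎

## 2. Stability from finite index

For a finite-dimensional unitary representation $V$ of $G$, put

$$B_V=(A\otimes\operatorname{End}V)^G.$$

Fix a free ultrafilter $\omega$ on $\mathbb N$. We denote norm ultrapowers by a subscript $\omega$. The following criterion answers a question of Kirchberg and Rørdam.

**2.1 Theorem** [O1]. *A non-zero separable unital $C^*$-algebra $D$ is $\mathcal Z$-stable if and only if $D_\omega\cap D'$ has no characters.*

We also use that, for separable algebras, $\mathcal Z$-stability is preserved by Morita equivalence and by inductive limits [TW]. The next proof adapts the connection between finite index and compact operators found in [KPW].

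**2.2 Theorem.** *If $B$ is $\mathcal Z$-stable, then so is every $B_V$. Consequently $(A\otimes\mathcal K(\mathcal H))^G$ is $\mathcal Z$-stable for every separable unitary $G$-module $\mathcal H$. In particular, $A\rtimes G$ is $\mathcal Z$-stable.*

*Proof.* The last two assertions follow from the first by taking inductive limits, since $A\rtimes G\cong(A\otimes\mathcal K(L^2G))^G$.

Let $d=\dim V$, $D=B_V$ and $D_1=B_{V\otimes\bar V}\supseteq D$. The normalized partial trace is a conditional expectation $F:D_1\to D$, and $d^2F-\mathrm{id}$ is completely positive. Let $e\in D_1$ be the projection onto the canonical invariant vector in $V\otimes\bar V$. Then $F(e)=d^{-2}$ and $eD_1e\cong B$. So the ideal $I$ of $D_1$ generated by $e$ is $\mathcal Z$-stable.

Suppose that $\chi$ is a character of $C=D_\omega\cap D'$. Let $(\pi,\xi)$ be the GNS representation of the state $\chi\circ F$ on $(D_1)_\omega\cap D'$. Then $\pi(c)\xi=\chi(c)\xi$ for $c\in C$. Consider the ideal $\mathcal I=I_\omega\cap D'$. A quasi-central approximate unit of $I$ gives an element of $\mathcal I$ dominating $e$, so $\pi(\mathcal I)\xi\ne0$.

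We claim that $\pi(\mathcal I)$ contains a non-zero compact operator. Suppose it does not. Call $k_1,\dots,k_m\in\mathcal I$ *admissible* if $[F(k_i^*k_j)]\le1$. For such a family $\sum k_ik_i^*\le d^2$. Hence

$$\Lambda=\sup\Big\|\pi\Big(\sum k_ik_i^*\Big)\Big\|,$$

taken over admissible families, is finite. Choose a family for which this norm exceeds $\Lambda-1/2$. Norms and essential norms agree on $\pi(\mathcal I)$. So there is a unit vector $\eta=\pi(k)\xi$, with $k\in\mathcal I$, which is orthogonal to every $\pi(k_i)\xi$ and satisfies

$$\Big\langle\pi\Big(\sum k_ik_i^*\Big)\eta,\eta\Big\rangle>\Lambda-1/2 .$$

The elements $F(k_i^*k)$ and $F(k^*k)-1$ lie in $\ker\chi$. Let $1-f$ run through an approximate unit of $\ker\chi$. Then the family $k_1,\dots,k_m,kf$ is admissible after multiplication by scalars tending to $1$. On the other hand,

$$\langle\pi(kf^2k^*)\eta,\eta\rangle\ge|\langle\eta,\pi(kf)\xi\rangle|^2=1 .$$

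This gives $\Lambda\ge\Lambda+1/2$, and the claim follows.

By functional calculus there is now a positive $k\in\mathcal I$ for which $\pi(k)$ is a non-zero projection of finite rank. Since $I\cong I\otimes\mathcal Z^{\otimes\infty}$, there is a unital homomorphism $\iota:\mathcal Z\to M(I)_\omega$ whose range commutes with the separable set $Dk\subseteq I_\omega$. For $a\in D$ we have

$$a\,\iota(z)k=ak\,\iota(z)=\iota(z)\,ak=\iota(z)k\,a,$$

so $\iota(z)k\in\mathcal I$. Then $z\mapsto\pi(\iota(z)k^2)$ is a non-zero finite-dimensional representation of $\mathcal Z$, which is impossible. Thus $C$ has no characters, and Theorem 2.1 applies. ∎

## 3. Comparison from invariant traces

A trace on $B$ need not extend to a trace on $A$, as the gauge action on $\mathcal O_2$ shows. The following lemma gives a sufficient condition.

**3.1 Lemma.** *Let $\sigma_V$ be a bounded positive trace on $B_V$ for each $V$, with $\sigma=\sigma_{\mathbb C}$ a state. Suppose that these traces are compatible with equivariant isometries $V\to V'$, and that*

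$$\sigma_{V\otimes W}(y\otimes1)=(\dim W)\,\sigma_V(y)\qquad\text{for all } V,\ W\text{ and } y\in B_V.$$

*Then $\sigma\circ E$ is a tracial state on $A$.*

*Proof.* The hypotheses give $\sigma_W(1)=\dim W$. So $\sigma_V$ is the ordinary trace on $(\operatorname{End}V)^G$.

Let $d=\dim V$ and $y\in B_V$. On $V\otimes\bar V^{\otimes n}$, let $e_j$ be the projection $e$ of Section 2, acting on $V$ and the $j$-th copy of $\bar V$. Let $\hat\sigma$ be the given trace for this representation, normalized to be a state. Since $e(y\otimes1)e=d^{-1}(\mathrm{id}\otimes\mathrm{Tr})(y)\,e$, we have

$$\hat\sigma(ye_j)=d^{-3}\sigma\big((\mathrm{id}\otimes\mathrm{Tr})(y)\big),\qquad \hat\sigma(y)=d^{-1}\sigma_V(y).$$

Neither value depends on $j$ or $n$. The contractions $e_j-d^{-2}$ are mutually orthogonal in $L^2(\hat\sigma)$, so their average has $2$-norm at most $n^{-1/2}$. Letting $n\to\infty$, we obtain

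$$\sigma_V=\sigma\circ(\mathrm{id}\otimes\mathrm{Tr}).$$

Now let $x\in A$ be $G$-finite. Write $\alpha_g(x)=\sum\phi_j(g)a_j$, where $(\phi_j)$ is an orthonormal basis of a finite-dimensional translation-invariant subspace of $L^2(G)$. The row $(a_j)$ belongs to $B_{\mathbb C\oplus V}$ for a suitable $V$. Therefore

$$\sigma(E(xx^*))=\sigma\Big(\sum a_ja_j^*\Big)=\sigma_V([a_i^*a_j])=\sigma\Big(\sum a_j^*a_j\Big)=\sigma(E(x^*x)).\qquad∎$$

We will use three known facts about Cuntz semigroups.

(a) The Cuntz semigroup of a $\mathcal Z$-stable algebra is a semimodule over $\mathrm{Cu}(\mathcal Z)$, and $\mathrm{Cu}$-morphisms between such semimodules are linear [APT, Sections 7.1 and 7.3]. So multiplication by the soft element $1/k$ is an additive order-preserving map $\mu_k$. It commutes with all $\mathrm{Cu}$-endomorphisms, and satisfies $k\mu_k(x)\le x\le(k+1)\mu_k(x)$.

(b) In a positively ordered abelian monoid, suppose that $x\le my$ for some $m$. Suppose also that $f(x)<1$ for every additive order-preserving map $f$ into $[0,\infty]$ with $f(y)=1$. Then $(k+1)x\le ky$ for some $k$ [OPR, Proposition 2.1].

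(c) If $f$ is a finite dimension function on a unital exact algebra, there is a unique bounded trace $\sigma$ with $d_\sigma(a)=\sup_{t>0}f([(a-t)_+])$ for all positive $a$ [BH, R1, Ha].

**3.2 Theorem.** *Suppose that $A$ is simple and that $B$ is exact and $\mathcal Z$-stable. Let $r,e\in B_+$ with $e\ne0$. If $d_\tau(r)<d_\tau(e)$ for every $\alpha$-invariant tracial state $\tau$ of $A$, then $r\precsim e$ in $A$. This includes the case in which there are no such states.*

*Proof.* The algebra $A$ is exact [BO], and hence so is each $B_V$. Let $\mathcal H$ contain every irreducible representation of $G$ with countably infinite multiplicity. Put

$$\Sigma=\mathrm{Cu}\big((A\otimes\mathcal K(\mathcal H))^G\big).$$

This is the equivariant Cuntz semigroup of [GS]. Positive elements of each $B_V$ have well-defined classes in it. For finite-dimensional $W\neq 0$ we have $\mathcal H\otimes W\cong\mathcal H$, so tensoring with $1_W$ gives an endomorphism $x\mapsto x\otimes W$ of $\Sigma$. Forgetting the action gives $\rho:\Sigma\to\mathrm{Cu}(A)$, with $\rho(x\otimes W)=(\dim W)\rho(x)$.

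Let $\preccurlyeq$ be the smallest additive preorder on $\Sigma$ which contains $\le$ and makes $x\otimes W$ equivalent to $(\dim W)x$ for all $x$ and $W$. Then $x\preccurlyeq y$ implies $\rho(x)\le\rho(y)$. By Theorem 2.2 and (a), the maps $\mu_k$ are defined on $\Sigma$ and preserve $\preccurlyeq$. Thus

$$(k+1)x\preccurlyeq ky\quad\Longrightarrow\quad x\le(k+1)\mu_k(x)\preccurlyeq k\mu_k(y)\le y. \tag{3.3}$$

Since $A$ is simple, $\sum x_i^*ex_i$ is invertible for some $G$-finite elements $x_i$. Take a finite-dimensional invariant subspace containing them, with a basis $(a_j)$ orthonormal for an invariant inner product. Then $\sum a_j^*ea_j$ is invertible, and the column $(a_j)$ is equivariant. So $[1]\le[e]\otimes W$ for some $W$. Hence $[r]\le[1]\preccurlyeq m[e]$ for some $m$.

Let $f$ be an additive map preserving $\preccurlyeq$, with $f([e])=1$. Then $1\le f([1])\le m$. So $f/f([1])$ restricts to a finite dimension function on each $B_V$. The traces supplied by (c) satisfy the hypotheses of Lemma 3.1, and give an invariant tracial state $\tau$ on $A$. For $t>0$,

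$$f([(r-t)_+])\le f([1])\,d_\tau(r)<f([1])\,d_\tau(e)\le f([e]).$$

By (b) and (3.3), $[(r-t)_+]\preccurlyeq[e]$. We apply $\rho$ and let $t\to0$. ∎

## 4. Central matrices from entropy

Simplicity and exactness play no part in this section. Let $\mathcal T$ be a non-empty closed convex set of $\alpha$-invariant tracial states of $A$. Put

$$J=\Big\{(a_n)\in\ell^\infty(A):\lim_\omega\sup_{\tau\in\mathcal T}\tau(a_n^*a_n)=0\Big\},\qquad A^\omega=\ell^\infty(A)/J .$$

Let $B^\omega$ be the image of $\ell^\infty(B)$. Let $\mathcal T_\omega$ be the set of limit traces $(a_n)\mapsto\lim_\omega\tau_n(a_n)$, with $\tau_n\in\mathcal T$. The map $E$ induces an expectation $A^\omega\to B^\omega$ which preserves them. Norms $\|\cdot\|_p$ and support projections refer to the von Neumann algebra of a given $\tau\in\mathcal T_\omega$. All estimates will be uniform in $\tau$.

We use the two usual diagonal arguments [KR]. The *$\varepsilon$-test* turns arbitrarily good bounded solutions of countably many relations into exact solutions. *Reindexing* lets us replace the constant sequences in such relations by any separable subset of the ultrapower.

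**4.1 Condition.** There is a unital copy of $M_2$ in $B^\omega\cap B'$.

We assume this for the whole section. It holds when $B$ is $\mathcal Z$-stable, because $\mathcal Z$ has a unique tracial state and admits contractive order zero maps from $M_2$ which are almost unital in trace.

Let $\mathcal S\subseteq A^\omega$ be a separable $C^*$-algebra containing $A$. By reindexing, there is a unital $M_2\subseteq B^\omega$ commuting with $E(\mathcal S)$. We call it *fresh* for $\mathcal S$. For $z\in\mathcal S$, the functional $y\mapsto\tau(zy)=\tau(E(z)y)$ is tracial on this $M_2$. Therefore $\tau(zy)=\tau(z)\operatorname{tr}(y)$.

We call a projection $p\in B^\omega$ *independent* if it commutes with $B$ and $\tau(bp)=\tau(b)\tau(p)$ for all $b\in B$ and $\tau\in\mathcal T_\omega$.

Any finite set of $G$-finite elements lies in the span of self-adjoint elements $v_0,\dots,v_m$ of some $A_S$, chosen so that

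- $v_0=2^{-1/2}$ and $\sum v_i^2=1$;
- $G$ transforms the tuple $(v_i)$ by orthogonal matrices.

To obtain these, take a small multiple of an orthonormal basis of a real invariant subspace, and complete it by $v_0$ and one more element of $B$.

The map $P(y)=\sum v_iyv_i$ is unital, completely positive, and symmetric for every trace. It commutes with $\alpha$, so it preserves $B^\omega$. For an integer $T\geq 1$ set

$$\Phi=\frac1T\sum_{t=0}^{T-1}P^t,\qquad K=(T+1)^{|S|},\qquad \delta=\frac{\log K}{T}.$$

Note that $\delta\to0$ as $T\to\infty$. For $X\ge0$ write $\operatorname{Ent}X=\tau(X\log X)$. The next lemma is an operator version of the entropy method for random walks [KV].

**4.2 Lemma.** *If $p$ is an independent projection, then*

$$0\le-\operatorname{Ent}\Phi(p)\le\tau(p)\log K,\qquad \sum_i\|[v_i,\Phi(p)^{1/2}]\|_2^2\le6\delta\,\tau(p).$$

*Proof.* Let $w$ be the row of all products of at most $T$ of the $v_i$. Let $g=E(w^*w)$, which is a matrix over $B$, and let $q$ be its support. By (1.1) and (1.2), $w^*w\le Kg$. Hence

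$$(\tau\otimes\mathrm{Tr})(q)=\lim_{\eta\to0}\tau\big(w(g+\eta)^{-1}w^*\big)\le K .$$

The right support of $wp$ is at most $qp$, which has trace at most $K\tau(p)$ by independence. The left support has the same trace as the right support. It dominates the supports of $P^T(p)$ and $\Phi(p)$. By Jensen's inequality, $-\operatorname{Ent}$ is at most $\tau(p)\log K$ on both elements. It is non-negative because they are contractions.

Next let $X\ge0$ and $Y=P(X)$. The formula $\mu(U\times U')=\sum\tau(v_i1_U(X)v_i1_{U'}(Y))$ defines a positive measure whose marginals are the distributions of $X$ and $Y$. Since $\int x\log y\,d\mu=\operatorname{Ent}Y$, we have

$$\begin{aligned}\beta:=\operatorname{Ent}X-\operatorname{Ent}Y&=\int\Big(x\log\frac xy-x+y\Big)d\mu\\&\ge\int(\sqrt x-\sqrt y)^2d\mu=\sum_i\|v_iX^{1/2}-Y^{1/2}v_i\|_2^2 .\end{aligned}$$

The term $i=0$ gives $\|X^{1/2}-Y^{1/2}\|_2^2\le2\beta$. It follows that $\sum\|[v_i,X^{1/2}]\|_2^2\le6\beta$.

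We apply this to $X=P^t(p)$ for $0\le t<T$. The resulting values of $\beta$ add up to at most $\tau(p)\log K$. Finally, the skew information $X\mapsto\|[v,X^{1/2}]\|_2^2$ is convex. This follows from concavity of the geometric mean [PW], applied to left and right multiplication by $X$. Averaging over $t$ gives the second estimate. ∎

The next lemma compares a difference of square roots with an expression which is linear in the difference.

**4.3 Lemma.** *Let $x_\pm\ge0$ and $\eta>0$. Put*

$$x=(x_+^2+x_-^2)^{1/2},\quad s=x+\eta,\quad y=x_+-x_-,\quad \Delta=x_+^2-x_-^2,$$

$$H=\operatorname{Ent}x^2-\operatorname{Ent}x_+^2-\operatorname{Ent}x_-^2,\qquad\gamma=(2H+4\eta)^{1/2}.$$

*If $x\le1$, then*

$$\|s^{-1}\Delta-y\|_2\le\gamma,\qquad\|x-x_+-x_-\|_2\le\gamma+\eta,\qquad\|y^2-x^2\|_1\le3(\gamma+\eta)\|x\|_2 .$$

*Moreover the self-adjoint element*

$$d=4\int_0^\infty s^{1/2}e^{-ts}\,\Delta\,e^{-ts}s^{1/2}\,t\,dt$$

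*satisfies $d^2\le2s^2$ and $\|d-y\|_2\le5\gamma$.*

*Proof.* Let $z$ be $x_+$ or $x_-$. Since $z^2\le s^2$, we have $\tau(z^4s^{-2})\le\tau(z^2)$. Together with the scalar inequality $1-a/b\le\log(b/a)$, this gives

$$\|s^{-1}z^2-z\|_2^2\le2\tau(z^2-z^3s^{-1})\le\tau(z^2\log s^2)-\operatorname{Ent}z^2 .$$

The two right-hand sides add up to at most $H+2\eta$. Subtracting and adding the two vectors gives the first two estimates, since $\|s^{-1}x^2-x\|\le\eta$. The third follows from $y^2-x^2=x^2-(x_++x_-)^2$.

Write $\Delta=scs$ with $\|c\|\le1$. We have $\int_0^\infty se^{-2ts}dt=1/2$ and $\int_0^\infty t^2s^3e^{-2ts}dt=1/4$. So the Cauchy–Schwarz inequality gives $\|s^{-1}d\|\le\sqrt2$, that is, $d^2\le2s^2$.

Let $R$ be the positive operator $\zeta\mapsto s\zeta s^{-1}$ on $L^2(\tau)$. Evaluating the integral gives $d=m(R)(s^{-1}\Delta)$, where $m(r)=4r^{3/2}/(1+r)^2$. This function is $2$-Lipschitz, and $m(1)=1$. As $y$ is self-adjoint,

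$$\|d-s^{-1}\Delta\|_2\le2\|s^{-1}\Delta-\Delta s^{-1}\|_2\le4\gamma.\qquad∎$$

We now prove an equivariant form of uniform property $\Gamma$. Square-root normalization and a central limit argument also appear in [O2].

**4.4 Proposition.** *Let $\lambda_1,\dots,\lambda_r\ge0$ have sum $1$. There are projections $q_1,\dots,q_r\in B^\omega\cap A'$ with sum $1$ such that $\tau(aq_j)=\lambda_j\tau(a)$ for all $a\in A$ and $\tau\in\mathcal T_\omega$.*

*Proof.* Fix $(v_i)$ and $T$. Let $N$ be large, and put $\eta=2^{-N}$. List the strings $w$ of signs of length $|w|<N$, with shorter strings first. For each $w$ in turn, choose a self-adjoint unitary $\epsilon_w$ of trace zero in an $M_2$ which is fresh for

$$\mathcal S_w=C^*(A,\ \epsilon_{w'}:w'\text{ precedes }w).$$

Set $p_\emptyset=1$ and $p_{w\pm}=p_w(1\pm\epsilon_w)/2$. These projections are independent. Put $x_w=\Phi(p_w)^{1/2}$, so that $\sum_{|w|=n}x_w^2=1$ for each $n\le N$.

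Apply Lemma 4.3 to the pair $x_{w+},x_{w-}$. This gives elements $s_w,y_w,d_w\in B^\omega$ and numbers $H_w,\gamma_w$. The sum of the $H_w$ telescopes, and Lemma 4.2 yields

$$\sum_wH_w=-\sum_{|w|=N}\operatorname{Ent}\Phi(p_w)\le\log K,\qquad\text{so}\qquad\sum_w\gamma_w^2\le2\log K+4 .$$

These bounds do not depend on $N$. Write $o(1)$ for quantities tending to $0$ as $N\to\infty$, uniformly in $\tau$. By Lemmas 4.2 and 4.3 and the Cauchy–Schwarz inequality,

$$\frac1N\sum_w\|d_w^2-x_w^2\|_1=o(1),\qquad\frac1N\sum_w\|[v_i,d_w]\|_2^2\le12\delta+o(1).$$

For $z\in\mathcal S_w$ we have $\tau(z\Phi(p_w\epsilon_w))=\tau(\Phi(z)p_w\epsilon_w)=0$. Since $x_{w+}^2-x_{w-}^2=\Phi(p_w\epsilon_w)$ and $s_w\in\mathcal S_w$, it follows that $\tau(zd_w)=0$. Also $d_w\in\mathcal S_{w'}$ for every later $w'$. Thus the $d_w$ are martingale differences, and so are the $[v_i,d_w]$.

Consequently $M=N^{-1/2}\sum_wd_w$ satisfies, for every contraction $a\in A$,

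$$\tau(aM)=0,\qquad\tau(aM^2)=\tau(a)+o(1),\qquad\|[v_i,M]\|_2^2\le12\delta+o(1).$$

Moreover $N^{-1}\sum d_w^2\le2N^{-1}\sum s_w^2\le8$. The non-commutative Burkholder–Gundy inequality [PX] bounds the $4$-norm of a self-adjoint martingale by a universal multiple of the $4$-norm of its square function. So $\|M\|_4$ is bounded by a universal constant.

Fix $\theta>0$ and apply Taylor's formula to $e^{ik\theta M}$. We may enlarge the span of the $v_i$, then take $T$ large, and then take $N$ large. The $\varepsilon$-test gives a unitary $U\in B^\omega\cap A'$ with

$$\big|\tau(aU^k)-(1-k^2\theta^2/2)\tau(a)\big|\le c\,|k\theta|^3\|a\|\qquad(a\in A,\ k\in\mathbb Z,\ \tau\in\mathcal T_\omega),$$

where $c$ is universal. By reindexing, we can choose such unitaries $U_1,\dots,U_n$ successively, with $A$ replaced by $C^*(A,U_1,\dots,U_{j-1})$ at the $j$-th step.

Take $\theta=t/\sqrt n$ and $W=U_1\cdots U_n$. As $n\to\infty$, the values $\tau(aW^k)$ approach $e^{-k^2t^2/2}\tau(a)$, uniformly in $\tau$. Letting $t\to\infty$, the $\varepsilon$-test gives a unitary $W\in B^\omega\cap A'$ with $\tau(aW^k)=0$ for all $k\ne0$. Thus $\tau(af(W))=\tau(a)\int_{\mathbb T}f$ for continuous $f$. We approximate the indicator functions of disjoint arcs of measures $\lambda_j$, and use the $\varepsilon$-test once more. ∎

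Non-commuting central elements will be constructed one trace at a time. We follow the spectral cutting argument of Connes [Co] and the maximality argument of Popa [Po].

**4.5 Proposition.** *Let $\tau\in\mathcal T$, and let $\mathcal N$ be the weak closure of $B$ in the GNS representation of $A$ for $\tau$. Given self-adjoint $a_1,\dots,a_l\in A$ and $\varepsilon>0$, there is a $u\in\mathcal N$ with*

$$u^2=0,\qquad u^*u+uu^*=1,\qquad\sum\|[a_i,u]\|_2^2\le\varepsilon .$$

*Proof.* We may take $\mathcal T=\{\tau\}$, so that $B^\omega$ is the tracial ultrapower of $\mathcal N$. We first prove a local statement:

$(*)$ For every $\varepsilon>0$ there is a non-zero partial isometry $u\in\mathcal N$ with $u^2=0$ and $\sum\|[a_i,u]\|_2^2\le\varepsilon\|u\|_2^2$.

By norm approximation, it is enough to treat a tuple $(v_i)$ as above. Fix $T$. By Lemma 4.2, the ratio $-\operatorname{Ent}\Phi(p)/\tau(p)$ is bounded on the non-zero independent projections. Choose $p$ for which it is within $\kappa>0$ of its supremum, and put $\eta=\kappa\tau(p)$.

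Take an $M_2$ fresh for $C^*(A,p)$, with matrix units $e_{jk}$ and Pauli matrices $\epsilon_1,\epsilon_2,\epsilon_3$. The projections $p(1\pm\epsilon_j)/2$ are independent. So Lemma 4.3 applies to each pair $\Phi(p(1\pm\epsilon_j)/2)^{1/2}$, with $H\le\kappa\tau(p)$. The three pairs have the same $x$ and $s$. Call their differences $y_1,y_2,y_3$, and let $x_\pm$ denote the third pair. We write $\approx$ for equality up to an error of $2$-norm $o(1)\tau(p)^{1/2}$ as $\kappa\to0$.

Put $\xi=(y_1+iy_2)/2$. Then

$$\xi\approx s^{-1}\Phi(pe_{12}),\qquad\xi^*\approx s^{-1}\Phi(pe_{21}),$$

$$\|\xi\|_2^2=(\tfrac12+o(1))\tau(p),\qquad\|[v_i,\xi]\|_2^2\le12\delta\,\tau(p).$$

The Powers–Størmer inequality gives $|y_3|\approx x\approx x_++x_-$. Let $e$ be the support of the positive part of $y_3$. Then $x_-e\approx0$ and $x_+(1-e)\approx0$. By complete positivity, $\Phi(pe_{12})=x_+cx_-$ for a contraction $c$. Since $\|s^{-1}x_\pm\|\le1$, we obtain $\xi e\approx0$ and $\xi^*(1-e)\approx0$. Thus $\xi\approx e\xi(1-e)$.

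Taking $\kappa$ small and lifting $\xi$ and $e$ to $\mathcal N$, we find a non-zero $\zeta\in\mathcal N$ with

$$\zeta^2=0,\qquad\|[v_i,\zeta]\|_2\le5\sqrt\delta\,\|\zeta\|_2\quad\text{for all } i.$$

For $t>0$, let $u_t$ be the polar part of $\zeta$ multiplied by $1_{(t,\infty)}(\zeta^*\zeta)$. Then $u_t^2=0$ and $\int\|u_t\|_2^2\,dt=\|\zeta\|_2^2$. The functions $f_t(a)=\operatorname{sign}(a)1_{\{a^2>t\}}$ satisfy

$$\int_0^\infty|f_t(a)-f_t(b)|^2dt\le|a-b|(|a|+|b|).$$

Applying this to the self-adjoint matrix $\begin{pmatrix}0&\zeta\\\zeta^*&0\end{pmatrix}$ gives

$$\int_0^\infty\|[v_i,u_t]\|_2^2\,dt\le2\|[v_i,\zeta]\|_2\|\zeta\|_2 .$$

So for large $T$ some $u_t$ satisfies $(*)$.

Now for any partial isometry $u\in\mathcal N$ with $u^2=0$, put $e_u=u^*u+uu^*$ and

$$\mathcal E(u)=\sum_i\Big(\|[e_ua_ie_u,u]\|_2^2+8\|e_ua_i(1-e_u)\|_2^2\Big).$$

This is at most a universal multiple of $\sum\|[a_i,u]\|_2^2$. Order these partial isometries by orthogonal enlargement. By Zorn's lemma there is a maximal $u$ with $\mathcal E(u)\le\varepsilon\tau(e_u)$.

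Suppose that $q=1-e_u\ne0$. The separable algebra $qC^*(A,q)q$, formed in the GNS representation, carries a strongly continuous $G$-action. Its fixed-point algebra is weakly dense in $q\mathcal Nq$, and it inherits Condition 4.1. So $(*)$ provides a non-zero $u'\in q\mathcal Nq$ with $\mathcal E'(u')\le\varepsilon\tau(e_{u'})$, where $\mathcal E'$ is formed from the elements $qa_iq$.

In $\mathcal E(u+u')$, the two new off-diagonal blocks of the $i$-th commutator contribute at most $8\|e_ua_ie_{u'}\|_2^2$. This is exactly the amount removed from the second term of $\mathcal E(u)$. Hence $\mathcal E(u+u')\le\mathcal E(u)+\mathcal E'(u')$, contrary to maximality. Thus $e_u=1$. ∎

The two propositions combine by a convexity argument like that of [CETW].

**4.6 Theorem.** *Under Condition 4.1, the algebra $B^\omega\cap A'$ contains a unital copy of $M_n$ for every $n$.*

*Proof.* Fix self-adjoint $a_1,\dots,a_l\in A$ and $\varepsilon>0$. For a contraction $u$ put

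$$f_u(\tau)=\|u^2\|_{2,\tau}^2+\|u^*u+uu^*-1\|_{2,\tau}^2+\sum_i\|[a_i,u]\|_{2,\tau}^2 .$$

For $u\in B$ this is a continuous affine function on $\mathcal T$. By Proposition 4.5 and Kaplansky's density theorem, for each $\tau\in\mathcal T$ there is such a $u$ with $f_u(\tau)<\varepsilon$.

Some convex combination $\sum\lambda_jf_{u_j}$ is therefore less than $\varepsilon$ on all of $\mathcal T$. Otherwise the Hahn–Banach theorem would give a probability measure on $\mathcal T$ at whose barycenter every $f_u$ is at least $\varepsilon$.

With $q_j$ as in Proposition 4.4, the contraction $u=\sum q_ju_j\in B^\omega$ satisfies

$$f_u(\tau)=\sum\lambda_jf_{u_j}(\tau|_A)<\varepsilon\qquad\text{for all }\tau\in\mathcal T_\omega.$$

The $\varepsilon$-test gives a unital $M_2$ in $B^\omega\cap A'$. Reindexing gives commuting copies, and so a unital $M_{2^k}$ for every $k$. For large $k$ this contains a copy of $M_n$ whose unit has trace at least $1-n2^{-k}$. A last use of the $\varepsilon$-test completes the proof. ∎

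## 5. Stability from the fixed-point algebra

Following Hirshberg and Orovitz [HO], a unital algebra $A\ne\mathbb C$ is *tracially $\mathcal Z$-absorbing* if it has the following property. For every finite $\mathcal F\subseteq A$, every $\varepsilon>0$, every non-zero $b\in A_+$ and every $n$, there is a completely positive contractive (c.p.c.) order zero map $\phi:M_n\to A$ such that $1-\phi(1)\precsim b$ and

$$\|[\phi(x),a]\|\le\varepsilon\|x\|\qquad(x\in M_n,\ a\in\mathcal F).\tag{$**$}$$

They prove that a simple such algebra has almost unperforated Cuntz semigroup. If it is also separable and nuclear, then it is $\mathcal Z$-stable [HO, Theorems 3.3 and 4.1].

To use this, we must improve the tracial centrality of Theorem 4.6 to norm centrality without leaving $B$. The method is that of [KR]. Let $\mathcal T$ now be the set of all invariant tracial states of $A$.

**5.1 Lemma.** *Suppose that $B$ is $\mathcal Z$-stable and $\mathcal T\ne\emptyset$. For all $\mathcal F$, $\varepsilon$ and $n$ there is a c.p.c. order zero map $\phi:M_n\to B$ which satisfies $(**)$ and has $d_\tau(1-\phi(1))<\varepsilon$ for every $\tau\in\mathcal T$.*

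*Proof.* C.p.c. order zero maps on $M_n$ lift from quotients [Lo, WZ]. Lift the embedding of Theorem 4.6 to such a map $\psi:M_n\to\ell^\infty(B)$. The coordinatewise action of $G$ is strongly continuous on the separable algebra

$$D=C^*(A,\psi(M_n))\subseteq\ell^\infty(A).$$

The invariant ideal $J\cap D$ contains $1-\psi(1)$ and all the commutators $[\psi(x),a]$ for $a\in A$. Take a quasi-central approximate unit for this ideal and average it over $G$. Since orbits are compact, the result $(e_k)$ is again a quasi-central approximate unit. It lies in $\ell^\infty(B)$.

The maps $(1-e_k)\psi(\cdot)$ define a c.p.c. order zero map modulo null sequences in $k$, and its range commutes with $A$. Lifting again, we obtain c.p.c. order zero maps $\psi_k:M_n\to\ell^\infty(B)$ with

$$\|[\psi_k(x),a]\|\to0,\qquad\operatorname{dist}(1-\psi_k(1),J)\to0 .$$

Apply the order zero functional calculus [WZ] with $f(t)=\min(2t,1)$. The maps $f(\psi_k)$ still commute asymptotically with $A$. For a positive contraction $h$ we have $d_\tau(1-f(h))\le2\tau(1-h)$. So for large $k$, a suitable coordinate of $f(\psi_k)$ is the required map. ∎

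**5.2 Theorem.** *Let a compact group $G$ act strongly continuously on a simple, separable, unital $C^*$-algebra $A$, and suppose that $A^G$ is $\mathcal Z$-stable.*

*(i) If $A^G$ is exact, then $A$ is tracially $\mathcal Z$-absorbing. In particular $A$ has strict comparison.*

*(ii) If $A^G$ is nuclear, then $A$ is nuclear and $A\cong A\otimes\mathcal Z$.*

*Proof.* Let $\mathcal F$, $\varepsilon$, $b$ and $n$ be given. The algebra $B=A^G$ contains $\mathcal Z$ unitally, so it has no finite-dimensional irreducible representations. Proposition 1.3 gives a non-zero positive contraction $e\in B$ with $e\precsim b$.

If $\mathcal T$ is empty, then $1\precsim e$ by Theorem 3.2, and we may take $\phi=0$.

Otherwise $\min_{\tau\in\mathcal T}\tau(e)>0$, because $A$ is simple and $\mathcal T$ is compact. We may assume that $\varepsilon$ is less than this minimum. Lemma 5.1 gives $\phi:M_n\to B$ satisfying $(**)$, with $d_\tau(1-\phi(1))<d_\tau(e)$ for all $\tau\in\mathcal T$. Both $1-\phi(1)$ and $e$ belong to $B$. So Theorem 3.2 gives

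$$1-\phi(1)\precsim e\precsim b .$$

This proves (i). If $B$ is nuclear then so is $A$ [BO], and (ii) follows from [HO]. ∎

A separable algebra of finite nuclear dimension with no elementary subquotients is $\mathcal Z$-stable [O3]. A simple, separable, unital, nuclear $\mathcal Z$-stable algebra has nuclear dimension at most one [CETWW]. We therefore obtain:

**5.3 Corollary.** *Let a compact group $G$ act on a simple, separable, unital $C^*$-algebra $A$. If $A^G$ has finite nuclear dimension and no non-zero elementary subquotient, then $A$ has nuclear dimension at most one.*
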